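\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,enumerate,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\rr}{\mathbb R}
\newcommand{\nn}{\mathbb N}
\newcommand{\ff}{\mathbb F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\gG}{\Gamma}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\partial}
\DeclareMathOperator{\tor}{tor}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\logtor}{logtor}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Reg}{Reg}
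\DeclareMathOperator{\covol}{covol}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\numberwithin{equation}{section}

\begin{document}
\title{Torsion growth of special aspherical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed aspherical $n$-manifold whose fundamental group is virtually compact special.
We determine the growth of the torsion in the $i$th homology of the finite covers of $M$ for every $i\ne (n-1)/2$, and so in all degrees when $n$ is even.
The normalized logarithm of the torsion converges over the directed set of all finite covers.
The limit is given by the torsion of a finitely generated abelian group, an integral form of $L^2$-homology, and it can be nonzero.
In the remaining degree we prove the upper bound predicted by L\"uck's approximation conjecture for $L^2$-torsion.
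\end{abstract}

\maketitle

\section{Introduction}
Let $G$ be a residually finite group with a finite classifying space.
Its finite index subgroups $\gG$ form a directed set, and $\lim_\gG$ will denote the limit over this set.
Such a limit exists exactly when the limits along all \emph{cofinal} chains exist and agree, where a chain is cofinal if every finite index subgroup contains one of its terms.
We study the torsion growth
\[
t_i^{(2)}(G)=\lim_\gG \frac{\logtor H_i(\gG;\zz)}{[G:\gG]},
\]
where $\logtor A=\log\abs{\tor A}$.

The main case of interest is the fundamental group of a closed aspherical $n$-manifold.
L\"uck \cite[Conjecture 1.12]{Lu13} conjectured that the growth is then zero for $i\neq (n-1)/2$, and that for $i=(n-1)/2$ it is, up to sign, the $L^2$-torsion $\rho^{(2)}(G)$.
Avramidi, Okun and Schreve \cite{AOS21} disproved the first assertion.
Their argument gives only lower bounds, and leaves open whether the limits exist and what they are.

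Okun and Schreve \cite{OS24} then found exact nonzero values for a different class of groups.
For the right-angled Artin group (RAAG) $A_L$ on a flag complex $L$, they showed that the growth along every residual chain is $\logtor H_{i-1}(L)$.
Their method, like the vanishing theorem of Abert, Bergeron, Fr\k{a}czyk and Gaboriau \cite{ABFG} on which it builds, needs many infinite cyclic subgroups with large normalizers.

We show that a formula of the same shape holds for all closed aspherical manifolds whose fundamental group is virtually compact special in the sense of Haglund and Wise \cite{HW}.
This class is closed under products and contains the Davis manifolds of right-angled Coxeter groups.
By \cite{Ag13} it contains all closed aspherical manifolds with cubulated hyperbolic fundamental group, such as the strict hyperbolizations of \cite{LR} and the standard arithmetic hyperbolic manifolds of \cite{BHW}.
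Our numerical invariants are multiplicative in finite covers, so we state the results for compact special groups.

\subsection*{Homology growth}
We first need an object to take the place of $H_{i-1}(L)$.

\begin{theorem}\label{t:integral}
Let $G$ be a compact special group.
For each $i$ there is a finitely generated abelian group $\cH_i(G)$ with the following property.
If $Z$ is $\zz$ or $\zz/p^a$, then the number of summands $Z$ in $H_i(\gG;\zz)$, divided by $[G:\gG]$, converges to the number of summands $Z$ in $\cH_i(G)$.
\end{theorem}

We call $\cH_i(G)$ the \emph{integral $L^2$-homology}.
Its rank is $b_i^{(2)}(G)$, and its torsion is read off from a Smith normal form of the boundary map over a noncommutative local ring.
For a RAAG, the spectral sequence of \cite[Section 5.1]{OS24} with coefficients in $\zz/p^a$ gives $\cH_i(A_L)=\bar H_{i-1}(L)$.

Theorem~\ref{t:integral} does not see a few cyclic summands of enormous order.
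This is the kind of torsion expected for hyperbolic $3$-manifolds, and controlling it is the main difficulty.
Our main theorem says that in a manifold it can matter in one degree only.

\begin{theorem}\label{t:main}
Let $G$ be the fundamental group of a closed aspherical $n$-manifold, and suppose that $G$ is compact special.
Then for every $i\neq (n-1)/2$ the limit $t_i^{(2)}(G)$ exists, and
\[
t_i^{(2)}(G)=\logtor\cH_i(G).
\]
\end{theorem}

Write $b_i^{(2)}(G;\ff_p)=\lim_\gG b_i(\gG;\ff_p)/[G:\gG]$.

\begin{corollary}\label{c:main}
Let $G$ be as in Theorem~\ref{t:main}.
\begin{enumerate}[\upshape(i)]
\item For $i\ne(n-1)/2$, the number $\exp t_i^{(2)}(G)$ is an odd integer.
\item If $n$ is even, then all $t_i^{(2)}(G)$ vanish if and only if $b_j^{(2)}(G;\ff_p)=0$ for all odd primes $p$ and all $j\neq n/2$.
\item For each odd prime $p$ there is such a group, with $n=14$, for which some $\exp t_i^{(2)}(G)$ is divisible by $p$.
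\end{enumerate}
\end{corollary}

So, away from degree $(n-1)/2$ and along cofinal chains, the mod $p$ phenomenon of \cite{AOS21} accounts for the whole failure of L\"uck's conjecture.
To our knowledge, (iii) gives the first closed aspherical manifolds whose torsion growth is shown to have a nonzero limit over all finite covers.
For real hyperbolic manifolds the groups $\cH_i(G)$ are torsion-free by a theorem of Chen \cite{Ch2}, and the formula gives zero.

The proof of Theorem~\ref{t:main} has three steps.
In Section~\ref{s:rebuilding} we give a variant of the rebuilding in \cite{ABFG,OS24} which allows denominators.
It takes as input two contractions over rational Novikov rings, and it bounds the torsion up to a group of bounded exponent.
Sections~\ref{s:novikov} and~\ref{s:integral} prove Theorem~\ref{t:integral}, which computes the part of bounded exponent.
Here we adapt Kielak's fibering theorem \cite{Ki,OS2} so that it uses only characters coming from hyperplanes.
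In Section~\ref{s:growth} we produce the two contractions.
This step builds on Choi's recent proof of the Singer conjecture for these manifolds \cite{Choi}; see also \cite{Links}.
The additional fact we need is that, in a suitable finite cover, the $L^2$-homology of every hyperplane injects in the middle degree.

\subsection*{\texorpdfstring{$L^2$}{L2}-torsion}
L\"uck's approximation conjecture \cite[Conjecture 1.11]{Lu13} predicts that $\sum_i(-1)^it_i^{(2)}(G)=\rho^{(2)}(G)$.
For odd $n$, Theorem~\ref{t:main} identifies all terms of this sum but one, and we prove that the last term is at most its predicted value.

\begin{theorem}\label{t:middle}
Let $G$ be as in Theorem~\ref{t:main}, with $n=2k+1$.
Then every limit point of $\logtor H_k(\gG;\zz)/[G:\gG]$ is at least $\logtor\cH_k(G)$ and at most
\[
(-1)^k\Big(\rho^{(2)}(G)-\sum_{i\ne k}(-1)^i\logtor\cH_i(G)\Big).
\]
\end{theorem}

For $n=3$ the upper bound is due to L\^e \cite{Le}, who proved it for all residual chains.
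Along the way we show that the Fuglede--Kadison determinant of each boundary map $\d_j$ with $j\neq (n+1)/2$ is the limit of the determinants in finite covers.
For general groups and matrices, determinant approximation is false \cite{Ka}.

\subsection*{Disclaimer}
Our limits are taken over all finite covers.
We prove nothing about residual chains which are not cofinal, such as the congruence towers of a hyperbolic manifold.
We also do not prove that the limit exists in degree $(n-1)/2$, or that the upper bound in Theorem~\ref{t:middle} is attained.

\subsection*{Notation}
A \emph{finite complex} over $\zz G$ is a bounded complex $C$ of finitely generated based free left modules.
The $G$-translates of its basis elements are called \emph{cells}.
We put $C_\gG=\zz[\gG\backslash G]\otimes_{\zz G}C$.
Norms are operator norms for the inner product in which the cells are orthonormal.
Given a ring homomorphism $\zz G\to R$, we say that $C$ is \emph{$m$-acyclic over $R$} if $H_i(R\otimes_{\zz G}C)=0$ for all $i\le m$.
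Equivalently, $R\otimes_{\zz G} C$ has a \emph{contraction}: an $R$-linear map $k$ of degree one, zero above degree $m$, with $\d k+k\d=1$ in degrees $\le m$.
For a commutative ring $R$ and a homomorphism $\phi\colon G\to\rr$, the Novikov ring $\widehat{RG}^\phi$ consists of the series $\sum a_gg$ with only finitely many terms below each value of $\phi$.

\section{Rebuilding with denominators}\label{s:rebuilding}

In this section $G$ is any group and $C$ is a finite complex over $\zz G$.
We use Gabber's inequality \cite[Proposition 9.1]{ABFG}: an integer matrix $A$ satisfies
\begin{equation}\label{e:gabber}
\logtor\coker A\le \rk A\cdot\log\max(\norm A,1).
\end{equation}
In particular $\logtor H_i(C_\gG)=O([G:\gG])$.

\begin{definition}\label{d:cheap}
The complex $C$ is \emph{rationally $m$-cheap} if for every $\eps>0$ there are an integer $N\geq1$, a number $B\ge2$ and a finite index subgroup $\gG_0$ with the following property.
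For each finite index $\gG\le\gG_0$ there is a degree one map $h$ on $\qq\otimes C_\gG$ such that, with $\theta=1-\d h-h\d$,
\begin{enumerate}[\upshape(i)]
\item $Nh$ is integral, and $\norm{Nh}$, $\norm{N\theta}$ and $\norm{N\theta\d}$ are at most $B$;
\item $\rk\theta\cdot\log B\le\eps[G:\gG]$ in each degree $\le m$.
\end{enumerate}
\end{definition}

It is enough to check this property after restricting to a finite index subgroup of $G$.

\begin{lemma}\label{l:cheap}
In the situation of Definition~\ref{d:cheap}, for $i\le m$ we have
\[
\log\abs{N\cdot\tor H_i(C_\gG)}\le\eps[G:\gG].
\]
\end{lemma}

\begin{proof}
Write $C_i$ for the chain groups of $C_\gG$.
The integral chain map $N\theta$ is homotopic over $\zz$ to multiplication by $N$.
Therefore the composite
\[
H_i(C_\gG)\xrightarrow{\ N\theta\ }C_i/N\theta\d C_{i+1}\longrightarrow C_i/\d C_{i+1}
\]
is $N$ times the inclusion.
So $N\cdot\tor H_i(C_\gG)$ is a subquotient of the torsion of the middle group, and \eqref{e:gabber} applies.
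\end{proof}

As in the work of Bieri and Renz \cite{BR}, a Novikov contraction lets one push most of a cyclic cover of degree $r$ into a thin strip.
This divides the rank by about $r$, but it costs a norm of $e^{O(r)}$, so \eqref{e:gabber} gains nothing.
A second, transverse contraction gives the gain we need.
Let $\widehat{\qq G}^\psi_\phi$ be the subring of $\widehat{\qq G}^\psi$ formed by the series on whose support $\phi$ is bounded.

\begin{proposition}\label{p:rebuild}
Let $\phi,\psi\colon G\to\zz$ be surjections.
If $C$ is $m$-acyclic over $\widehat{\qq G}^\phi$ and over $\widehat{\qq G}^\psi_\phi$, then $C$ is rationally $m$-cheap.
\end{proposition}

\begin{proof}
Extend $\phi$ and $\psi$ to cells by $\phi(ge)=\phi(g)$ and $\psi(ge)=\psi(g)$ for basis elements $e$.
Choose $c$ so that $\d$ changes each of them by at most $c$.

Let $k_\psi$ be a contraction over $\widehat{\qq G}^\psi_\phi$.
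Truncating a contraction over $\widehat{\qq G}^\phi$ gives a map $k_0$ over $\qq G$ such that the chain map $P=1-\d k_0-k_0\d$ strictly increases $\phi$ in degrees $\le m$.
Then $k_\phi=k_0\sum_{\nu\geq0}P^\nu$ is again a contraction.
We regard $k_\phi$ and $k_\psi$ as matrices indexed by cells.

Let $r$ and $s$ be coprime.
Divide the cells into blocks according to the value of $\lfloor\phi/r\rfloor$, and let $h_\phi$ be obtained from $k_\phi$ by deleting all entries between different blocks.
Put $\theta_\phi=1-\d h_\phi-h_\phi\d$, and let $\pi_\phi$ be the projection onto the cells where $\phi$ is within $c$ of $r\zz$.
Define $h_\psi$, $\theta_\psi$ and $\pi_\psi$ in the same way, using $\psi$ and $s$.
All these maps send cells to finite chains and commute with $\gG_0=\phi^{-1}(r\zz)\cap\psi^{-1}(s\zz)$.
So they act on $\qq\otimes C_\gG$ for $\gG\le \gG_0$.
Set
\[
h=h_\psi+\theta_\psi h_\phi+\theta_\psi\theta_\phi h_\psi,
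\qquad\text{so that}\qquad
\theta=1-\d h-h\d=\theta_\psi\theta_\phi\theta_\psi .
\]

We estimate the rank of $\theta$ in degrees $\le m$.
Let $\chi$ be $\phi$ or $\psi$, and consider two cells killed by $\pi_\chi$.
The entry of $\d h_\chi+h_\chi\d$ between them equals that of $\d k_\chi+k_\chi\d=1$ if they lie in the same block, and it is zero otherwise.
Hence
\begin{equation}\label{e:split}
\theta_\chi=\pi_\chi\theta_\chi+(1-\pi_\chi)\theta_\chi\pi_\chi .
\end{equation}
The map $\theta_\psi$ changes $\phi$ by at most a constant $c'$ which is independent of $s$.
Let $\pi'$ be the projection onto the cells where $\phi$ is within $c+c'$ of $r\zz$.
By \eqref{e:split} for $\psi$, each of $\theta_\psi\pi_\phi$ and $\pi_\phi\theta_\psi$ is a sum of two maps factoring through $\pi_\psi\pi'$.
Then \eqref{e:split} for $\phi$ gives
\[
\rk\theta\le\rk(\theta_\psi\pi_\phi)+\rk(\pi_\phi\theta_\psi)\le4\rk(\pi_\psi\pi')\le c_1\frac{[G:\gG]}{rs}.
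\]
The last inequality holds because $(\phi,\psi)$ maps $G$ onto $\zz/r\times\zz/s$.

Only the powers $P^\nu$ with $\nu\le r+O(1)$ contribute to $h_\phi$.
So its entries have a common denominator $e^{O(r)}$, and its absolute row and column sums are $e^{O(r)}$.
The same quantities for $h_\psi$ are bounded in terms of $s$ alone.
Row and column sums bound the norm on every $\qq\otimes C_\gG$.
Thus (i) holds with $\log B\le c_2r+c_3(s)$, where $c_1$ and $c_2$ do not depend on $r$, $s$ or $\gG$.
Now
\[
\frac{\rk\theta\cdot\log B}{[G:\gG]}\le\frac{c_1c_2}{s}+\frac{c_1c_3(s)}{rs},
\]
and (ii) follows by taking first $s$ and then $r$ large.
\end{proof}

\section{Special groups and Novikov rings}\label{s:novikov}

From now on $X$ is a compact connected special cube complex, $G=\pi_1X$ is nontrivial, and $X_H$ is the cover corresponding to a subgroup $H$.

\subsection{Walls}
We recall some facts from \cite{HW}.
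There is a local isometry from $X$ to the Salvetti complex of a RAAG.
It embeds $G$ in the RAAG, and it labels the edges and hyperplanes of $X$ by generators.
We call the hyperplanes \emph{walls}.
A wall $Y$ is compact, embedded, two-sided, aspherical and $\pi_1$-injective, and $\pi_1Y$ is separable in $G$.
Intersection with $Y$ defines a \emph{wall class} $G\to\zz$, which is either zero or onto.
Let $W(X)\subset H^1(X;\rr)$ be the span of the wall classes.
In a finite cover, a wall class pulls back to a sum of wall classes.

Put $G_0=G$.
Given $G_j$, let $X_j=X_{G_j}$, let $K_j$ be the common kernel of the wall classes of $X_j$, and let $G_{j+1}$ be their common kernel mod $2$.
These subgroups are normal in $G$, and $K_{j+1}\le K_j\le G_{j+1}$.
The group $G_j/K_j$ is free abelian of finite rank, and $\Hom(G_j/K_j,\rr)=W(X_j)$.
The next lemma is a version of an argument of Agol \cite{Ag08}.

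\begin{lemma}\label{l:residual}
$\bigcap_jG_j=1$.
\end{lemma}

\begin{proof}
Represent $g\neq1$ by an edge loop $e_1\cdots e_\ell$ which lifts to a geodesic in the universal cover.
Its label is a reduced word in the RAAG.
We claim that the lifts of $e_a$ and $e_b$ to $X_j$ cross different walls whenever $0<b-a\le j$.
This implies that $g\notin G_{\ell+1}$.

The claim is empty for $j=0$.
Assume it for $j$, and suppose that $e_a$ and $e_b$, with $0<b-a\le j+1$, cross the same wall $Y$ of $X_{j+1}$.
Let $v$ be the label of $Y$.
Join their midpoints along the edge path and return inside $Y$.
This loop projects to a loop $\gamma$ in $X_j$ which has even intersection number with every wall.
The return path crosses only walls whose labels are adjacent to $v$.

Suppose that some $e_c$ with $a<c<b$ has a label not adjacent to $v$, possibly $v$ itself.
By induction, its wall in $X_j$ is crossed by none of the other edges $e_a,\dots,e_b$.
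So $\gamma$ crosses that wall exactly once, which is impossible.
Thus all the intermediate labels are adjacent to $v$.
Since the word is reduced, $e_a$ and $e_b$ cross $Y$ in the same direction.
Then $\gamma$ has intersection number $\pm1$ with the image of $Y$, which is again impossible.
\end{proof}

In particular $W(X_j)\neq0$ for all $j$.

\subsection{Skew fields}
Let $\ff$ be a field.
A subgroup $H$ of a RAAG is bi-orderable, and we let $D_H=D_{\ff H}$ be the skew field generated by $\ff H$ in a Malcev--Neumann ring.
By Hughes's theorem \cite{Hu}, it does not depend on the order.
We use the following facts.
The first three are standard consequences of this description.

\begin{enumerate}[\upshape(D1)]
\item If $K\le H$, then $D_K\subset D_H$, and elements of distinct cosets $Kt$ are left independent over $D_K$.
They span $D_H$ if $K$ has finite index.
If $K$ is normal and $H/K\cong\zz^d$, then $D_H$ is the Ore field of fractions of the crossed product $D_K*H/K$.
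\item The map $g\mapsto g^{-1}$ extends to an anti-involution $x\mapsto x^*$ of $D_H$.
\item A homomorphism $\chi\colon H\to H/K\cong\zz^d\to\rr$ defines a valuation $v_\chi$ on $D_H$.
It is the minimum of $\chi$ on the support, for any bi-order making $\chi$ nondecreasing.
It is compatible with passing to subgroups, and $v_\chi(\sum x_tt)=\min(v_\chi(x_t)+\chi(t))$ for a sum over distinct cosets as in (D1).
Writing $x\neq 0$ as an Ore fraction shows that $v_\chi(x)$ is continuous in $\chi\in\Hom(H/K,\rr)$.
\item (Choi \cite[Theorem 3.5]{Choi}.) We have $D_H\otimes_{\ff H}D_H=D_H$, and $\Tor_j^{\ff H}(D_H,D_H)=0$ for $j>0$.
\end{enumerate}

\subsection{Expansions}
Call $\phi\in W(X_j)$ \emph{generic} if its kernel is $K_j$.
In that case the $\phi$-Novikov completion of $D_{K_j}*G_j/K_j$ is a skew field containing both $D_{G_j}$ and $\widehat{\ff G_j}^\phi$.
So it makes sense to ask whether an element of $D_{G_j}$ lies in $\widehat{\ff G_j}^\phi$.

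Fix a generic $\phi_i\in W(X_i)$ for each $i$, and put
\[
\phi_{j,\eps}=\sum_{i\le j}\eps^i\phi_i|_{G_j}\in W(X_j).
\]
These are generic for all $\eps$ outside a countable set, which we discard.
A statement holds \emph{eventually} if, for every sufficiently large $j$, it holds for all sufficiently small $\eps>0$.
Fix transversals $T_j$ for $G_j$ in $G$, with $T_0=\{1\}$.
Then $D_G=\bigoplus_{t\in T_j}D_{G_j}t$, and right multiplication by $x\in D_G$ has a matrix $[x]_j$ over $D_{G_j}$.
In this section and the next, matrices and operators act on the right.

With $H^1(X_j;\rr)$ in place of $W(X_j)$, the following is essentially the main technical result of \cite{Ki}; see also \cite{OS2}.
We need the restriction to wall classes, so we give a proof.

\begin{proposition}\label{p:expand}
For each $x\in D_G$, the entries of $[x]_j$ eventually lie in $\widehat{\ff G_j}^{\phi_{j,\eps}}$.
\end{proposition}

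\begin{proof}
The elements with this property form a subring containing $\ff G$.
Let $x\ne0$ belong to it.
We must show that $x^{-1}$ does too.

We first factor right multiplication by $x$, which we call $Y_{-1}$.
Put $K_{-1}=G$.
Suppose that $Y_{i-1}$ is a $D_{G_i}$-linear operator sending each $t\in T_i$ to $y_tt$, where $0\ne y_t\in D_{K_{i-1}}\subset D_{G_i}$.
Splitting off the $\phi_i$-leading term, write
\[
y_t=g_t\,y_t'\,(1-p_t),\qquad g_t\in K_{i-1},\quad y'_t\in D_{K_i},\quad p_t\in D_{K_{i-1}},\quad v_{\phi_i}(p_t)>0.
\]
Let $V_i$, $Y_i$ and $P_i$ be the $D_{G_i}$-linear operators which are diagonal in the basis $T_i$, with entries $g_t$, $y_t'$ and $p_t$.
Then $Y_{i-1}=V_iY_i(1-P_i)$.
The operator $Y_i$ multiplies each element of $G$ on the left by a conjugate of some $y'_t$, so the construction can be repeated.
We obtain
\[
[x]_j=U_jY_j(1-P),\qquad U_j=V_0\cdots V_j,\qquad 1-P=(1-P_j)\cdots(1-P_0).
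\]
In the basis $T_j$, the matrix $U_j$ is monomial with entries in $G_j$, and $Y_j$ is diagonal with entries in $D_{K_j}$.

Extend $\phi_i$ to a function $f_i\colon G\to\rr$ with $f_i(\gamma g)=\phi_i(\gamma)+f_i(g)$ for $\gamma\in G_i$.
Put $f=\sum_{i\le j}\eps^if_i$ and $\phi=\phi_{j,\eps}$.
Call a matrix $Q$ over $D_{G_j}$ \emph{positive} if $v_\phi(Q_{us})+f(s)-f(u)>0$ for all $u,s\in T_j$.
Positive matrices are closed under sums, differences and products.
We claim that each $P_i$, and hence $P$, is positive when $\eps$ is small.

For $u\in T_j$ we have $uP_i=pu$, where $p\in D_{K_{i-1}}$ is a $G_i$-conjugate of some $p_t$.
Write $p=\sum_cq_cc$, where $c$ runs over a transversal for $K_{i-1}\cap G_j$ in $K_{i-1}$ and $q_c\in D_{K_{i-1}\cap G_j}$.
By (D3), $v_{\phi_i}(q_c)+\phi_i(c)>0$ for every $c$.
The characters $\phi_l$ with $l<i$ vanish on $K_{i-1}$.
So, for $q_c\neq0$, continuity in (D3) gives
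\[
v_\phi(q_c)+f(cu)-f(u)=\eps^i\big(v_{\phi_i}(q_c)+\phi_i(c)+o(1)\big)\qquad\text{as }\eps\to0 .
\]
This proves the claim.

Eventually, then, $P$ is positive and $Y_j(1-P)=U_j^{-1}[x]_j$ has entries in $\widehat{\ff G_j}^\phi$.
The leading terms of its diagonal entries are the entries of $Y_j$, so these lie in $\ff K_j$.
Fix one such index $j_0$.
For $j>j_0$, each diagonal entry of $Y_j$ comes from one of $Y_{j-1}$ by conjugating, deleting terms, and multiplying on the left by a group element.
So the ratios $a^{-1}b$ of distinct elements in the support of such an entry lie in a fixed finite set of nontrivial conjugacy classes of $G$.
They also lie in the normal subgroup $K_j$.
By Lemma~\ref{l:residual}, for large $j$ each support is a single element, and $Y_j$ is invertible over $\ff G_j$.

It follows that $P$ eventually has entries in $\widehat{\ff G_j}^\phi$.
Since $P$ is positive, the series $\sum P^\nu$ converges over this ring, and $[x^{-1}]_j=(\sum P^\nu)Y_j^{-1}U_j^{-1}$.
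\end{proof}

We now pass to integral characters.
For a commutative ring $R$, call an element of $\widehat{RG_j}^\phi$ \emph{stable} if it lies in $\widehat{RG_j}^\psi$ for all $\psi$ in a neighborhood of $\phi$ in $W(X_j)$.
Consider families, indexed by $(j,\eps)$, of $T_j\times T_j$ matrices with stable entries in $\widehat{RG_j}^{\phi_{j,\eps}}$.
Let $\cN_R$ be the ring of such families which are eventually defined, modulo eventual equality.
It contains $RG$.

\begin{corollary}\label{c:germs}
\hfill
\begin{enumerate}[\upshape(i)]
\item The map $x\mapsto([x]_j)$ embeds $D_{\ff G}$ in $\cN_\ff$.
\item Finitely many elements of $\cN_R$, together with finitely many identities among them, can be realized by matrices over $\widehat{RG_j}^\psi$, for some $j$ and some surjection $\psi\colon G_j\to\zz$ in $W(X_j)$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), by Proposition~\ref{p:expand} it suffices to show that if a stable matrix $Z$ is invertible over $\widehat{\ff G_j}^\phi$, then its inverse is stable.
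Choose a finite truncation $Z'$ of $Z^{-1}$ so that $\phi\geq1$ on the support of $P=1-ZZ'$.
The vertices of a small simplex around $\phi$ are bounded below on this support.
By convexity, every $\psi$ close enough to $\phi$ is at least $1/2$ on it.
Hence $Z^{-1}=Z'\sum P^\nu$ is stable.

For (ii), choose $(j,\eps)$ where the identities hold.
Then move $\phi_{j,\eps}$ to a nearby nonzero rational point of $W(X_j)$ and rescale.
\end{proof}

\section{Integral \texorpdfstring{$L^2$}{L2}-homology}\label{s:integral}

For a matrix $A$ over $RG$, let $A_\gG$ be the induced map between sums of copies of $R[\gG\backslash G]$.
For a field the next proposition is known; see \cite{Lu94}, \cite{AOS24} and \cite[Lemma 3.3]{Ch2}.
The last of these also truncates Novikov series.
The new point is the normal form over $\zz/p^a$.

\begin{proposition}\label{p:length}
Let $R$ be $\qq$ or $\zz/p^a$, and let $A$ be a matrix over $RG$.
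Then the length of the $R$-module $\coker A_\gG$, divided by $[G:\gG]$, converges to an integer.
If $R$ is a field, the limit is the dimension of the cokernel of $A$ over $D_{RG}$.
\end{proposition}

\begin{proof}
We first find invertible matrices $U$ and $V$ over $\cN_R$ such that $\Delta=UAV$ is diagonal with entries in $R$.
For a field this is Gaussian elimination in $D_{RG}\subset\cN_R$.

Let $R=\zz/p^a$ and $D=D_{\ff_pG}$.
Let $\Lambda$ be the smallest subring of $\cN_R$ which contains $RG$ and the inverses of all its elements that are units of $\cN_R$.
The reduction $\cN_R\to\cN_{\ff_p}$ is onto with nilpotent kernel, so an element is a unit exactly when its reduction is.
It follows that $\Lambda$ maps onto $D$, and that $\Lambda$ is a local ring whose maximal ideal $J$ is nilpotent.

We claim that $J=p\Lambda$.
Put $\bar\Lambda=\Lambda/p\Lambda$ and $\bar J=J/p\Lambda$.
The elements of $\Lambda$ which can be moved across the tensor sign in $\bar\Lambda\otimes_{\ff_pG}D$ form a subring closed under inverses.
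Hence $\bar\Lambda\otimes_{\ff_pG}D=\bar\Lambda\otimes_{\bar\Lambda}D=D$.
Now tensor $0\to\bar J\to\bar\Lambda\to D\to0$ with $D$ over $\ff_pG$.
By (D4) we get $\bar J\otimes_{\ff_pG}D=0$.
Its quotient $\bar J\otimes_{\bar\Lambda}D=\bar J/\bar J^2$ then vanishes, and $\bar J=0$ by nilpotence.
Thus each nonzero element of $\Lambda$ is a power of $p$ times a unit.
Elimination, with a pivot of least exponent at each step, produces $U$, $V$ and $\Delta$.

By Corollary~\ref{c:germs}(ii), we may regard $\Delta=UAV$ and $A=U^{-1}\Delta V^{-1}$ as identities of block matrices over $\widehat{RG_j}^\psi$, where $\psi\colon G_j\to\zz$ is onto.
Let $\gG\le G_j$ have finite index, with $\psi(\gG)=r\zz$, and let $\Omega=(\gG\cap\ker\psi)\backslash G_j$.
Each level set of $\psi$ on $\Omega$ has $[G_j:\gG]/r$ elements, and the levels $0,\dots,r-1$ map bijectively onto $\gG\backslash G_j$.

A Novikov matrix $Z$ acts on vector-valued functions on $\Omega$ with support bounded below.
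Let $Z^{[r]}$ be its compression to the levels $0,\dots,r-1$.
If $Z$ and $Z'$ lower $\psi$ by at most $c$, then $(ZZ')^{[r]}-Z^{[r]}Z'^{[r]}$ factors through the levels in $[-c,0)\cup[r,r+c)$.
Also $A^{[r]}$ agrees with $A_\gG$ outside a bounded number of levels.
The length of the image of a map is subadditive and does not increase under composition.
So the images of $A_\gG$ and $\Delta^{[r]}$ have the same length up to $O([G:\gG]/r)$.
Finally, $\Delta^{[r]}$ is a sum of $[G:\gG]$ copies of $\Delta$, and $r\to\infty$ along the directed set.
\end{proof}

By universal coefficients, the proposition implies that every finite complex $C$ over $\zz G$ satisfies
\begin{equation}\label{e:semi}
\dim H_j(D_{\qq G}\otimes C)\le\dim H_j(D_{\ff_2G}\otimes C).
\end{equation}
By L\"uck's theorem \cite{Lu94}, the left side is the $L^2$-Betti number of $C$.

\begin{proof}[Proof of Theorem~\ref{t:integral}]
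Let $C$ be the chain complex of the universal cover of $X$.
The case $Z=\zz$ follows from Proposition~\ref{p:length} with $R=\qq$.

The torsion of $H_i(\gG)$ is that of the cokernel of $\d_{i+1}$ on $C_\gG$.
If $\lambda_a$ is the length of this cokernel mod $p^a$, then the number of summands $\zz/p^a$ is $2\lambda_a-\lambda_{a-1}-\lambda_{a+1}$.
After division by $[G:\gG]$, this converges to an integer $\mu(p^a)\geq0$.
By \eqref{e:gabber}, the sum $\sum\mu(p^a)\log p^a$ over all prime powers is finite.
So almost all $\mu(p^a)$ vanish, and we define
\[
\cH_i(G)=\zz^{b_i^{(2)}(G)}\oplus\bigoplus_{p,a}(\zz/p^a)^{\mu(p^a)}.\qedhere
\]
\end{proof}

Again by \eqref{e:gabber}, the number of summands $\zz/p^a$ in $H_i(\gG)$ with $a>E$ is $O([G:\gG]/E)$.
Hence, for every integer $N\geq1$,
\begin{equation}\label{e:modN}
\lim_\gG\frac{\log\abs{\tor H_i(\gG)\otimes\zz/N}}{[G:\gG]}=\log\abs{\tor\cH_i(G)\otimes\zz/N}.
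\end{equation}
Taking $N=\abs{\tor\cH_i(G)}$ gives
\begin{equation}\label{e:lower}
\liminf_\gG\frac{\logtor H_i(\gG)}{[G:\gG]}\geq\logtor\cH_i(G).
\end{equation}
Note also that $\cH_i(G')\cong\cH_i(G)^{[G:G']}$ if $G'$ has finite index in $G$.

\section{Torsion growth}\label{s:growth}

For the rest of the paper, $X$ is homotopy equivalent to a closed $n$-manifold.
The case $n=1$ is trivial, and we are free to pass to finite covers.
So we assume that $n\geq2$ and that the manifold is orientable.
Let $C$ be the chain complex of the universal cover of $X$, and put
\[
m=\lfloor n/2\rfloor-1.
\]

\subsection{The homology of a wall}
The next lemma is a form of Choi's diagonal argument \cite[Proposition 4.4]{Choi}; compare \cite[Section 9]{Links}.
We need compact supports and the borderline degree, and we give a proof by Smith theory.

\begin{lemma}\label{l:square}
Let $Z$ be a locally finite, finite-dimensional simplicial complex.
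Let $V$ be a local system of $\ff_2$-vector spaces with $H_c^j(Z;V\otimes V)=0$ for $j<n$.
If $2i\le n$ and $0\ne a\in H^i_c(Z;V)$, then $a\smile a\neq0$ in $H_c^{2i}(Z;V\otimes V)$.
In particular $H^i_c(Z;V)=0$ for $2i<n$.
\end{lemma}

\begin{proof}
Let $\zz/2$ swap the factors of $Z\times Z$ and of $V\boxtimes V$.
By equivariant cohomology we mean the hypercohomology of $\zz/2$ with coefficients in the finitely supported cochains.
It is a module over $H^*(\zz/2;\ff_2)=\ff_2[u]$.

Represent $a$ by a cocycle $\alpha$.
The line it spans is a direct summand of the complex $E=C^*_c(Z;V)$.
So $\alpha\otimes\alpha$ spans an equivariant direct summand of $E\otimes E$, the cellular cochain complex of $Z\times Z$.
Its equivariant class $w$, of degree $2i$, therefore satisfies $u^\nu w\ne0$ for all $\nu$.

In the barycentric subdivision of $Z\times Z$, the diagonal is a subcomplex and the remaining simplices are permuted freely.
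So the equivariant cohomology relative to the diagonal vanishes in high degrees, and $w$ must restrict nontrivially to the diagonal.
The equivariant cohomology of the diagonal is computed by a spectral sequence with terms $H^s(\zz/2;H^t_c(Z;V\otimes V))$.
By hypothesis, it injects into the ordinary cohomology in degrees $\le n$.
There $w$ becomes $a\smile a$.
\end{proof}

\begin{proposition}\label{p:inject}
Let $S\le G$ be a separable subgroup with a finite classifying space, and let $\ff$ be $\ff_2$ or $\qq$.
Then $H_j(S;D_{\ff G})=0$ for $2j>n$.
If $n=2k$, then there is a finite index subgroup $G'\geq S$ such that $H_k(S;D_{\ff G})\to H_k(G';D_{\ff G})$ is injective.
\end{proposition}

\begin{proof}
First let $\ff=\ff_2$.
Triangulate $X$, order its vertices, and fix a fundamental cycle.
For a left $\ff_2S$-module $V$, Poincar\'e duality and Shapiro's lemma give
\begin{equation}\label{e:pd}
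H^j_c(X_S;V)=H^j(G;\Ind_S^GV)\cong H_{n-j}(S;V).
\end{equation}
Take $V=D_S$.
The involution identifies $H_*(S;V\otimes V)$ with $\Tor_*^{\ff_2S}(D_S,D_S)$.
So Lemma~\ref{l:square} applies by (D4), and $H_j(S;D_S)=0$ for $2j>n$.
Extending scalars gives the first assertion.

Now let $n=2k$.
For $a,b\in H^k_c(X_S;D_S)$, form $a\smile b$, apply the $S$-invariant map $x\otimes y\mapsto x^*y$ to the coefficients, and evaluate on the lifted fundamental cycle.
This defines a sesquilinear form $\lambda$ on the finite-dimensional right $D_S$-space $H^k_c(X_S;D_S)$.
By (D4) and \eqref{e:pd}, the last two operations identify $H^n_c(X_S;V\otimes V)$ with $D_S$.
So $\lambda(a,a)\ne0$ for $a\neq0$, by Lemma~\ref{l:square}.
Hence the Gram matrix of a basis $a_1,\dots,a_d$ is invertible over $D_S$.

Represent the $a_l$ by cocycles supported in a finite subcomplex of $X_S$.
Since $S$ is separable, this subcomplex embeds in some intermediate finite cover $X_{G'}$, by Scott's criterion \cite{Sc}.
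Push the cocycles forward by summing over the fibers of $X_S\to X_{G'}$.
Under \eqref{e:pd} this is the natural map $H_k(S;D_S)\to H_k(G';D_G)$, since both are induced by $\Ind_S^GD_S\to\Ind_{G'}^GD_G$.
Because the subcomplex embeds, the images of the $a_l$ have the same Gram matrix for the analogous form on $H^k(X_{G'};D_G)$.
So they are independent over $D_G$, which is the required injectivity.

The first assertion also applies to $G'$.
Therefore $H_{k+1}(G',S;D_{\ff_2G})=0$.
The groups $H_*(S;\cdot)$ and $H_*(G',S;\cdot)$ are computed by finite complexes over $\zz G$.
By \eqref{e:semi}, their vanishing passes from $\ff_2$ to $\qq$, and this gives both assertions over $\qq$.
\end{proof}

Taking $S=G$ and using duality recovers Choi's theorem that $H_j(G;D_{\ff G})=0$ for $2j\neq n$.
From here on the ground field is $\qq$.
Say that $X$ has \emph{injective walls} if, for every finite cover $X_\gG$ and every wall $Y$ in it, the map $H_j(Y;D_\gG)\to H_j(X_\gG;D_\gG)$ is injective for $2j\geq n$.
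This property passes to finite covers.

\begin{corollary}\label{c:inject}
Some finite cover of $X$ has injective walls.
\end{corollary}

\begin{proof}
If $n$ is odd, this follows from the first assertion of Proposition~\ref{p:inject}.
If $n=2k$, choose a subgroup $G'$ for the fundamental group $S$ of each wall of $X$.
Let $G''$ be a finite index normal subgroup of $G$ contained in all of them, and let $\gG\le G''$ have finite index.
After conjugating $\gG$, a given wall of $X_\gG$ has fundamental group $\gG\cap S$ for one of these $S$.
By (D1) and Shapiro's lemma, $H_k(G';D_{G'})=H_k(\gG;D_\gG)$, and $H_k(\gG\cap S;D_\gG)$ is a direct summand of $H_k(S;D_{G'})$.
So the map in question is the restriction of an injective map.
\end{proof}

\subsection{Infinite cyclic covers}
For a surjection $\phi\colon G\to\zz$, let $R_\phi=D_{\ker\phi}*\zz\subset D_G$.
This is a skew Laurent polynomial ring, and hence a principal ideal domain.
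The plan of the next proof, which treats hypersurfaces first and then their span, is the one Chen used for odd-dimensional congruence hyperbolic manifolds in \cite{Ch1}.
The second step also follows from the seminorm theorem of \cite{Ch1,JKS}.

\begin{proposition}\label{p:twisted}
Suppose that $X$ has injective walls.
Then $C$ is $m$-acyclic over $R_\phi$ for every surjection $\phi\colon G\to\zz$ in $W(X)$.
\end{proposition}

\begin{proof}
Suppose first that $\phi$ is the class of a wall $Y$, and put $H=\ker\phi$.
Then $H_j(G;R_\phi)=H_j(X_H;D_H)$ is a finitely generated $R_\phi$-module.
Its torsion submodule $T$ is finite-dimensional over $D_H$, and it is the kernel of the map to $H_j(G;D_G)$.

A lift of $Y$ cuts $X_H$ into two halves.
The space $T$ is carried by a finite subcomplex and is invariant under deck translations, so it is carried by each half.
By Mayer--Vietoris, $T$ lies in the image of $H_j(Y;D_H)$.
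For $2j\geq n$ this last group injects into $H_j(G;D_G)$, so $T=0$.
Thus $H_j(G;R_\phi)$ is free for $2j\geq n$, and it is zero for $2j>n$.
If $i\le m$, then $2(n-i-1)\geq n$, and universal coefficients give $H^{n-i}(G;R_\phi)=0$.
By Poincar\'e duality and (D2), $H_i(G;R_\phi)=0$.

For general $\phi$, choose a basis of $W(X)$ consisting of wall classes.
It embeds $Q=G/K_0$ in $\zz^d$ with finite index, and we may assume that $d\geq2$.
Put $E=D_{K_0}$.
The ring $R_\phi$ is the Ore localization of $E*Q$ at the nonzero elements supported in $\ker\phi$.
So we must show that each $z\in H_i(G;E*Q)$, with $i\le m$, is killed by such an element.

Let $Q^+=Q\cap\nn^d$, ordered by total degree and then lexicographically.
By the first case, for each $l$ the class $z$ is killed by a nonzero element supported in $\{q\in Q^+: q_l=0\}$.
Let $a_l$ be the largest point of its support.
If $q\in Q^+$ dominates some $a_l$ in every coordinate, then $qz$ is an $E$-combination of elements $q'z$ with $q'\in Q^+$ smaller than $q$.
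If $q$ dominates no $a_l$, then for each $l$ some coordinate other than the $l$th is bounded by a constant.
So at least two coordinates of $q$ are bounded.
It follows that the elements $qz$, with $q\in Q^+$ of degree at most $r$, span a space of dimension $O(r^{d-2})$.

The number of these $q$ is of order $r^d$, and $\phi$ takes $O(r)$ values on them.
So for large $r$ there is a linear relation among the $qz$ with $q$ in a single coset of $\ker\phi$.
Translating this relation into $\ker\phi$ gives the required element.
\end{proof}

\subsection{Proof of the main theorem}

\begin{theorem}\label{t:cheap}
Every finite complex over $\zz G$ which is chain homotopy equivalent to $C$ is rationally $m$-cheap.
\end{theorem}

\begin{proof}
Acyclicity is a homotopy invariant, so it suffices to verify the hypotheses of Proposition~\ref{p:rebuild} for $C$ and a finite index subgroup of $G$.
By Corollary~\ref{c:inject}, we may assume that $X$ has injective walls.

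The complex $C$ is $m$-acyclic over $D_G$.
Apply Corollary~\ref{c:germs} to the entries of a contraction, and replace $G$ by the resulting subgroup.
Now $C$ is $m$-acyclic over $\widehat{\qq G}^\phi$ for some surjection $\phi\colon G\to\zz$ in $W(X)$.
This persists in finite index subgroups $G'$, because $\widehat{\qq G}^\phi=\widehat{\qq G'}^\phi\otimes_{\qq G'}\qq G$.

Put $H=\ker\phi$.
By Proposition~\ref{p:twisted} there is a contraction over $R_\phi$.
Its entries are finite sums of terms $xg$ with $x\in D_H$ and $g\in G$.
Apply Corollary~\ref{c:germs} to these terms, using the chain $G_j$ of the new group $G$.
We obtain a contraction over some $\widehat{\qq G_j}^\psi$.

Since $H$ is normal, each entry of $[xg]_j$ is an element of $D_{H\cap G_j}$ times an element of $G_j$.
We have $K_j\le K_0\le H$, so $D_{H\cap G_j}$ is the field of fractions of $D_{K_j}*(H\cap G_j)/K_j$.
The expansions of its elements are therefore supported in $H$.
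Thus $\phi$ is constant on the support of each entry of $[xg]_j$, and the contraction is defined over $\widehat{\qq G_j}^\psi_\phi$.
After rescaling $\phi$ on $G_j$, Proposition~\ref{p:rebuild} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $i\le m$ and $\eps>0$, and take $N$ from Theorem~\ref{t:cheap}.
We have
\[
\logtor H_i(\gG)=\log\abs{N\cdot\tor H_i(\gG)}+\log\abs{\tor H_i(\gG)\otimes\zz/N}.
\]
By Lemma~\ref{l:cheap} and \eqref{e:modN}, the upper limit of $\logtor H_i(\gG)/[G:\gG]$ is at most $\eps+\logtor\cH_i(G)$.
Together with \eqref{e:lower}, this proves the theorem for $i\le m$.

If $i>m$ and $i\neq(n-1)/2$, then $n-1-i\le m$.
Poincar\'e duality gives $\tor H_i(\gG)\cong\tor H_{n-1-i}(\gG)$ for all $\gG$, and hence $\tor\cH_i(G)\cong\tor\cH_{n-1-i}(G)$.
This settles the remaining degrees.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
By \eqref{e:modN} and universal coefficients,
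\[
b_j^{(2)}(G;\ff_p)=b_j^{(2)}(G)+\dim(\tor\cH_j(G)\otimes\ff_p)+\dim(\tor\cH_{j-1}(G)\otimes\ff_p).
\]
Also $b_j^{(2)}(G)=0$ for $2j\ne n$.
So the groups $\cH_*(G)$ have no $p$-torsion if and only if $b_j^{(2)}(G;\ff_p)=0$ for $2j\neq n$.
This holds for $p=2$ by Choi's theorem, which gives (i) and (ii).

For odd $p$ there is a closed aspherical $7$-manifold $M$, with virtually compact special fundamental group, such that $b_4^{(2)}(\pi_1M;\ff_p)>0$; see \cite{AOS21} and \cite[Theorem C]{AOS24}.
By the K\"unneth formula, a special finite cover of $M\times M$ has $b_8^{(2)}(G;\ff_p)>0$.
This gives (iii).
\end{proof}

\section{\texorpdfstring{$L^2$}{L2}-torsion}\label{s:l2}

Let $\det'A$ be the product of the nonzero singular values of a matrix $A$.
If $A$ is integral, then
\begin{equation}\label{e:covol}
\det{}'A=\covol(\ker A)\covol(\im A),
\end{equation}
and both factors are at least $1$.
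For a finite complex $E$ over $\zz G$, let $\Reg_i$ be the covolume of the image of $H_i(E_\gG)$ in the harmonic chains.
The image of $H^i(E_\gG)$ is the dual lattice, and has covolume $1/\Reg_i$.
From \eqref{e:covol} one gets the standard identity \cite[Section 2]{BV}
\begin{equation}\label{e:identity}
\sum_i(-1)^i\logtor H_i(E_\gG)=\sum_i(-1)^i\big(\log\det{}'\d_{i+1}+\log\Reg_i\big).
\end{equation}
Our sign convention is $\rho^{(2)}=\sum_i(-1)^i\log\det_G\d_{i+1}$, where $\det_G$ is the Fuglede--Kadison determinant.

Let $F$ be the spectral density function of a boundary map $\d$ of $E$, and let $s$ run over its nonzero singular values on $E_\gG$.
The normalized spectral measures converge weakly, and the normalized ranks converge as well \cite{Lu94}.
So for every $\delta>0$,
\begin{equation}\label{e:spectral}
\lim_\gG\frac1{[G:\gG]}\sum_s\log\max(s,\delta)=\int_{0+}^\infty\log\max(\lambda,\delta)\,dF(\lambda).
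\end{equation}
As $\delta\to0$, the right side decreases to $\log\det_G\d$.
In particular,
\begin{equation}\label{e:upper}
\limsup_\gG\frac{\log\det'\d}{[G:\gG]}\le\log\det{}_G\d .
\end{equation}

\begin{lemma}\label{l:det}
Suppose that $E$ is rationally $m$-cheap.
\begin{enumerate}[\upshape(i)]
\item If $i\le m$, then $\lim_\gG\log\det'\d_{i+1}/[G:\gG]=\log\det_G\d_{i+1}$.
\item If $i\le m+1$ and $b_i^{(2)}(E)=0$, then $\limsup_\gG\log\Reg_i/[G:\gG]\le0$.
If moreover $i\le m$, then the limit exists and is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\eps$, and take $N$, $B$, $h$ and $\theta$ as in Definition~\ref{d:cheap}.
Choose $\delta>0$, independent of $\gG$, such that $\norm h+\norm{1-h\d}\le1/\delta$.

(i) Let $q$ be the rank of $\theta\d_{i+1}$.
Choose $q$ cells whose images under this map are independent.
Let $A$ be the restriction of $N\theta\d_{i+1}$ to their span, and let $a_1\le\dots\le a_q$ be its singular values.
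Then $a_l\le B$, and $\prod a_l\geq1$ since $A$ is integral.

On the real vector space $\im\d_{i+1}$, define $\kappa=A^{-1}N\theta$.
For a boundary $b$, the cycle $b'=b-\d\kappa b$ is killed by $\theta$, so $b'=\d hb'$.
Hence
\[
\sigma=h+(1-h\d)\kappa
\]
is a right inverse of $\d_{i+1}$ on its image.
Let $s_1\le s_2\le\cdots$ be the nonzero singular values of $\d_{i+1}$.
Then $1/s_l$ is at most the $l$th largest singular value of $\sigma$.
This gives $\delta/s_l\le B/a_l$ for $l\le q$, and $\delta/s_l\le1$ for $l>q$.
Therefore
\[
\sum_l\log\max(s_l,\delta)-\log\det{}'\d_{i+1}\le\sum_{l\le q}\log(B/a_l)\le q\log B\le\eps[G:\gG].
\]
Together with \eqref{e:spectral} and \eqref{e:upper}, this proves (i).

(ii) Let $L$ be the lattice of integral $i$-chains killed by $\theta\d$.
By \eqref{e:covol} applied to $N\theta\d$, its covolume is at most $e^{\eps[G:\gG]}$.
Its sublattices have covolume at least $1$, so the same bound holds for every torsion-free quotient of $L$, with the quotient metric.

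The integral map $N(1-h\d)$ sends $L$ into the cycles, since $\d(1-h\d)=\theta\d$.
The cycles lie in $L$, and on them this map is multiplication by $N$.
Composing with harmonic projection, we get a map of norm at most $N/\delta$ from $L$ onto a finite index subgroup of the homology lattice.
So
\[
\log\Reg_i\le\eps[G:\gG]+b_i(E_\gG)\log(N/\delta),
\]
and $b_i(E_\gG)=o([G:\gG])$.

If $i\le m$, argue in the same way with the integral $i$-cochains killed by the transpose of $\theta\d_{i+1}$.
This lattice contains the cocycles.
The transpose of $N\theta$ sends it into the cocycles, and acts as $N$ on cohomology.
This gives the corresponding bound for $1/\Reg_i$.
\end{proof}

By Poincar\'e duality, the dual complex $C^{n-*}$ is chain homotopy equivalent to $C$.
So Theorem~\ref{t:cheap} and Lemma~\ref{l:det} apply to both complexes.
The boundary map of $C^{n-*}$ in degree $i+1$ is the transpose of $\d_{n-i}$, and its $i$th regulator is $1/\Reg_{n-i}$.
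Part (i) of the lemma gives the following.

\begin{corollary}\label{c:det}
For every $j\neq(n+1)/2$, the boundary map $\d_j$ of $C$ satisfies
\[
\lim_\gG\frac{\log\det'\d_j}{[G:\gG]}=\log\det{}_G\d_j .
\]
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{t:middle}]
The lower bound is \eqref{e:lower}.
We have $n=2k+1$ and $m=k-1$, and all $L^2$-Betti numbers of $G$ vanish.
Multiply \eqref{e:identity} for $C$ by $(-1)^k/[G:\gG]$.
By Corollary~\ref{c:det}, the determinants other than that of $\d_{k+1}$ converge to their $L^2$-analogues.
By Lemma~\ref{l:det}(ii) for $C$ and $C^{n-*}$, the regulators outside degrees $k$ and $k+1$ do not contribute to the limit.
The remaining terms are
\[
\frac{\log\det'\d_{k+1}+\log\Reg_k-\log\Reg_{k+1}}{[G:\gG]}.
\]
Their upper limit is at most $\log\det_G\d_{k+1}$.
This follows from \eqref{e:upper}, and from Lemma~\ref{l:det}(ii) in degree $m+1=k$ for both complexes.
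Hence
\[
\limsup_\gG\,(-1)^k\sum_i(-1)^i\frac{\logtor H_i(\gG)}{[G:\gG]}\le(-1)^k\rho^{(2)}(G).
\]
By Theorem~\ref{t:main}, the normalized torsion in each degree $i\ne k$ converges to $\logtor\cH_i(G)$, and the upper bound follows.
\end{proof}

\end{document}
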